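\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent\textbf{Proof.\ }}{\hfill$\blacksquare$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Beyond Poisson and Gamma spaces:\\ the classification of orthogonal Appell systems}
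\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kondratiev, da Silva, Streit and Us \cite{KSSU} showed that Gamma noise has an orthogonal generalized Appell system, and obtained from it a Fock type realization of Gamma space. We determine all analytic measures which have such a system, in finite or infinite dimension, and give their chaos decomposition. No independence, stationarity, infinite divisibility or locality is assumed. Every such measure is a continuous product of elementary measures of six explicit types. In finite dimension this solves Letac's problem: every natural exponential family with quadratic variance function is, up to an affine map, a product of simple quadratic families and Wishart families.
\end{abstract}

\tableofcontents

\section{Introduction}

The non-Gaussian calculus of \cite{KSS} attaches a system of polynomials to a measure and a transformation of its test functions. In general one only obtains a biorthogonal expansion from it. In this paper we find all the cases in which the polynomials are orthogonal.

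Let us recall the construction. Let $\mu$ be a measure on the dual of a space $\cN$ of test functions, with Laplace transform $l_\mu$ holomorphic at zero, and let $\alpha$ be an invertible holomorphic transformation near zero. The generalized Appell polynomials are defined by
\[
\frac{\exp\la\omega,\alpha(z)\ra}{l_\mu(\alpha(z))}=\sum_{n=0}^\infty\frac1{n!}P^\alpha_n(z;\omega).
\]
For Gaussian and Poisson noise, $\alpha(z)=z$ and $\alpha(z)=\log(1+z)$ give the Hermite and Charlier polynomials and the usual Fock space. The main result of \cite{KSSU} concerns Gamma noise, $\log l_\mu(\varphi)=-\int\log(1-\varphi)\,d\sigma$. With $\alpha(z)=z/(1+z)$ it can be written as
\begin{equation}\label{gamma}
\int P_n^\alpha(z)P_m^\alpha(w)\,d\mu=\delta_{nm}\,n!\sum_{\pi\in\mathfrak S_n}\ \prod_{c\ \mathrm{cycle\ of}\ \pi}\int (zw)^{|c|}\,d\sigma .
\end{equation}

The resulting extended Fock space was studied in \cite{KL}. Lytvynov \cite{Ly} extended (\ref{gamma}) to Pascal and Meixner noise; see \cite{BLM} for the place of these among L\'evy noises and \cite{Ro} for variable parameters. These works deal with scalar noises with independent values. The transformation acts pointwise, and the possible laws are those in the one-dimensional list of Meixner \cite{Me} and Morris \cite{Mo}.

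Without independence the question is already difficult for $\cN=\R^m$. There, orthogonality means that $\mu$ generates a natural exponential family with quadratic variance function \cite{Fe,Po}. The classification of these families was proposed by Letac \cite{Le}, who settled the affine case. Casalis settled the homogeneous case, which gives the Wishart families \cite{C91}, and the \emph{simple} case, in which the quadratic term at the mean $z$ is a multiple of $z\otimes z$, and which gives $2m+4$ types \cite{C96}. Recent work on related subclasses includes the description of $1$-Meixner vectors by Jordan algebras \cite{CDS} and the geometry of constant Hessian sectional curvature \cite{Sa}. To our knowledge the general problem has remained open.

Our main result, Theorem \ref{main}, answers the question in all dimensions. If a centered measure $\mu$ has an orthogonal Appell system, then its one-particle space is a direct integral $\int_S^\oplus H_t\,d\sigma(t)$ and
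\[
\log l_\mu(\xi)=\int_S\kappa_t(\xi_t)\,d\sigma(t).
\]
Each $\kappa_t$ is of Poisson--Gauss, multinomial, negative multinomial, Gamma, hyperbolic or Wishart type, possibly in infinitely many variables. The multinomial and Wishart types occur only at atoms of $\sigma$, whose possible masses are determined exactly. Conversely, such a decomposition implies orthogonality, with $\alpha$ the inverse of the gradient of $\log l_\mu$. The space $S$ is not given in advance: it is constructed from the third and fourth cumulants of $\mu$. Gamma noise is the case where all fibres are one-dimensional and of Gamma type.

In Section \ref{s2} we show that orthogonality produces a binary and a ternary product on $\cN$. Section \ref{s3} contains the main new step, an identity for the fourth cumulant (Proposition \ref{key}). It splits the one-particle space into a part where the variance function is simple in each fibre and a part which is a Jordan algebra. The two parts are identified in Section \ref{s4}. In Section \ref{s5} we obtain the classification, the solution of Letac's problem and the general form of (\ref{gamma}).

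\section{Orthogonal Appell systems}\label{s2}

Throughout, $\cN$ is a real separable complete locally convex space, for example $\R^m$ or $\cD=C_0^\infty(\R^d)$. Holomorphic means continuous and holomorphic on complex lines. Such maps have continuous Taylor coefficients, and their Taylor series converge on balanced neighborhoods \cite{Din}.

\subsection{Definition and properties}

Put $X_\xi(\omega)=\la\omega,\xi\ra$, and let $\mu$ be a probability measure on the $\sigma$-algebra of $\cN'$ generated by these functions. We write $\E$ for its expectation. We call $\mu$ \emph{analytic} if $l_\mu(\theta)=\E e^{X_\theta}$ exists and is holomorphic near $0\in\cN_\C$, and $X_\xi$ is not a.s.\ constant for $\xi\ne0$. A translation of $\mu$ only translates the polynomials, so we always take $\mu$ centered. Set
\[
k=\log l_\mu,\qquad \la x,y\ra=\E X_xX_y,\qquad x,y\in\cN .
\]
The completion $H$ of $\cN$ for this scalar product is the one-particle space. It is separable, and $X_h\in L^2(\mu)$ is defined for every $h\in H$. Scalar products are extended bilinearly to complex vectors, and gradients refer to them.

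A \emph{transformation} is a biholomorphic map $\alpha$ between neighborhoods of zero in $\cN_\C$, real on $\cN$, with $\alpha(0)=0$. After a linear change of the variable $z$ we may and do assume $\alpha'(0)=I$. We put
\[
\beta=\alpha^{-1},\qquad V(z)=\beta'(\alpha(z))=\alpha'(z)^{-1},\qquad e(z)=\exp\big(X_{\alpha(z)}-k(\alpha(z))\big).
\]

\begin{definition}
Write $e(z)=\sum_nP_n^\alpha(z)/n!$ with $P_n^\alpha$ homogeneous of degree $n$ in $z$. The pair $(\mu,\alpha)$ is \textbf{orthogonal} if $\E P_n^\alpha(z)P_m^\alpha(w)=0$ for all $n\neq m$ and $z,w\in\cN$.
\end{definition}

Near zero we have
\begin{equation}\label{K}
\E\, e(z)e(w)=e^{K(z,w)},\qquad K(z,w)=k(\alpha(z)+\alpha(w))-k(\alpha(z))-k(\alpha(w)).
\end{equation}
Let $K_{n,m}$ be the part of $K$ of bidegree $(n,m)$. Orthogonality means that $K_{n,m}=0$ for $n\ne m$; we then write $K_n=K_{n,n}$. In finite dimension the next statement is known \cite{Fe,Po}.

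\begin{proposition}\label{quad}
The pair $(\mu,\alpha)$ is orthogonal if and only if $\beta=\nabla k$ and $V(z)$ is a polynomial of degree at most two in $z$.
\end{proposition}

\begin{proof}
Assume orthogonality. The part of $K$ linear in $w$ is $k'(\alpha(z))w$, and it equals $K_1=\la z,w\ra$. Thus $\beta=\nabla k$ and $\la V(z)x,y\ra=k''(\alpha(z))(x,y)$. If $\alpha_2$ is the quadratic term of $\alpha$, the part of $K$ quadratic in $w$ gives
\begin{equation}\label{K2}
\la V(z)w,w\ra=\la w,w\ra-2\la z,\alpha_2(w)\ra+2K_2(z,w).
\end{equation}
Hence $V$ has degree at most two.

Conversely, $\beta=\nabla k$ and (\ref{K}) imply
\begin{equation}\label{pde}
\partial_zK[V(z)\xi]-\partial_wK[V(w)\xi]=\la w-z,\xi\ra,\qquad \xi\in\cN.
\end{equation}
Suppose that $K_{n,j}=0$ whenever $n>j$ and $j\le m$; this is true for $m=0$. If $V$ has degree at most two and $n\ge m+2$, the part of (\ref{pde}) of bidegree $(n,m)$ reduces to $\partial_wK_{n,m+1}[\xi]=0$. Induction and the symmetry of $K$ finish the proof.
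\end{proof}

From here to the end of Section \ref{s4} the pair $(\mu,\alpha)$ is orthogonal.

\subsection{The two products on the space of test functions}

Write $V(z)=I+L_z+Q_z$, with $L_z$ linear and $Q_z$ quadratic in $z$. These are symmetric operators on $\cN$. Define continuous products on $\cN$ by
\[
x\circ y=L_xy,\qquad Q_{x,y}=Q_{x+y}-Q_x-Q_y,\qquad \{x,u,y\}=D(x,u)y=Q_{x,y}u .
\]
They determine $\beta$, because the power series $z(s)=\beta(s\xi)$ is the unique solution of
\begin{equation}\label{ric}
z'=\xi+\xi\circ z+Q_z\xi,\qquad z(0)=0 .
\end{equation}
Put $A(x,y;u,v)=\la\{x,u,y\},v\ra$. By (\ref{K2}), $A(z,z;w,w)=4K_2(z,w)$. So $A$ is symmetric in each pair and under exchange of the pairs, and $D(x,u)^*=D(u,x)$. Expanding $k''(\theta)=V(\beta(\theta))$ we find the third and fourth cumulants
\begin{equation}\label{cum}
k_3(x,y,u)=\la x\circ y,u\ra,\qquad k_4(x,y,u,v)=\la x\circ y,u\circ v\ra+A(x,y;u,v).
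\end{equation}
Their symmetry shows that $\circ$ is commutative and that
\begin{equation}\label{LL}
[L_x,L_y]=\Delta(x,y):=D(x,y)-D(y,x),\qquad D(x,x)=2Q_x+L_{x\circ x}-L_x^2 .
\end{equation}

An operator $T$ on $\cN$ with an adjoint on $\cN$ is called \emph{structural} if
\begin{equation}\label{str}
A(Tx,y;u,v)+A(x,Ty;u,v)=A(x,y;T^*u,v)+A(x,y;u,T^*v).
\end{equation}
In operator form this reads
\begin{equation}\label{str2}
[T,D(x,u)]=D(Tx,u)-D(x,T^*u),\qquad TQ_x+Q_xT^*=Q_{Tx,x}.
\end{equation}

\begin{lemma}\label{structural}
The operators $L_\xi$ and $D(\xi,\eta)$ are structural. The gradients $y_n=\nabla_zK_n(z,w)$ are given by
\begin{equation}\label{yn}
y_1=w,\qquad y_2=Q_wz,\qquad y_{n+2}=Q_wQ_zy_n .
\end{equation}
\end{lemma}

\begin{proof}
Sort the terms of (\ref{pde}) by the difference of their degrees in $z$ and $w$:
\begin{align*}
\partial_zK[\xi]-\partial_wK[Q_w\xi]&=\la w,\xi\ra,\\
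\partial_zK[L_\xi z]-\partial_wK[L_\xi w]&=0,\\
\partial_zK[Q_z\eta]-\partial_wK[\eta]&=-\la z,\eta\ra .
\end{align*}
The first and third equations give (\ref{yn}). They also show that the commutator of the two vector fields appearing in them annihilates $K$, that is,
\[
\partial_zK[D(\xi,\eta)z]-\partial_wK[D(\eta,\xi)w]=0.
\]
In bidegree $(2,2)$, this equation and the second one are (\ref{str}).
\end{proof}

For $T=D(\xi,\eta)$, (\ref{str2}) is the defining identity of a real Jordan triple system. It implies the fundamental formula $Q_{Q_xy}=Q_xQ_yQ_x$, see \cite[\S2]{Lo}.

We shall use the following estimate several times. If $T$ is symmetric for a positive semidefinite form, the sequence $|T^ny|$ is logarithmically convex by the Schwarz inequality. Therefore
\begin{equation}\label{logc}
\limsup_n|T^ny|^{1/n}\le C\quad\Longrightarrow\quad |Ty|\le C|y| .
\end{equation}

\begin{lemma}\label{bounded}
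The operators $L_x$, $Q_x$ and $D(x,y)$ are bounded on $H$ and depend continuously on $x,y\in\cN$ in operator norm.
\end{lemma}

\begin{proof}
The map $\nabla_zK=\alpha'(z)\big(\beta(\alpha(z)+\alpha(w))-z\big)$ is holomorphic with values in $\cN_\C$. By (\ref{yn}) its Taylor series at $z=w=x$ is $\sum_nQ_x^nx$. Thus $x_n=Q_x^nx\to0$ in $\cN$ for all $x$ in a symmetric neighborhood of zero. The fundamental formula gives $Q_{x_n}=Q_x^{2n+1}$, whence
\[
|Q_x^{n+1}y|^2=\la Q_{x_n}y,Q_xy\ra\longrightarrow0,\qquad y\in\cN .
\]
By (\ref{logc}), $\|Q_x\|\le1$. The operators $V(\pm x)=I\pm L_x+Q_x$ are covariances of exponentially tilted measures, hence nonnegative, so $\|L_x\|\le2$. Homogeneity, polarization and (\ref{LL}) give the rest.
\end{proof}

In particular $k_3$, $k_4$ and $A$ extend by continuity when any one argument lies in $H$.

\subsection{Independent components}

An orthogonal projection $P$ of $H$ is \emph{central} if it commutes with all $L_x$, $Q_x$ and $D(x,y)$. Then $P(x\circ y)$ and $P\{x,u,y\}$ depend only on $Px,Pu,Py$. So $P\cN$ inherits both products and the identities between them.

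\begin{lemma}\label{indep}
Let $P$ be central.
\begin{enumerate}
\item The families $(X_h)_{h\in PH}$ and $(X_h)_{h\in(I-P)H}$ are independent, and for $\theta$ near $0\in\cN$
\[
\log\E e^{X_{P\theta}}=k_P(\theta):=\int_0^1\la\beta(s\theta),P\theta\ra\,ds .
\]
\item For $x\in\cN$ the series $\exp\sum_{n\ge1}\frac{s^n}{n}\la PQ_x^{n-1}x,x\ra$ has nonnegative coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Since $|\E e^{iX_h}-1|\le|h|^2/2$, the function $\psi(h)=\log\E e^{iX_h}$ is defined on the open unit ball of $H$. Its second derivative $\psi''(h)(u,v)$ is jointly continuous. Let $\xi,x,y\in\cN$. For small real $s$ we have $\psi''(s\xi)=-V(\beta(is\xi))$, so
\[
\psi''(s\xi)(Px,y)=\psi''(s\xi)(x,Py).
\]
Both sides are real analytic in $s$ for $|s\xi|<1$, because $X_\xi,X_x,X_y$ have exponential moments and $X_{Px},X_{Py}\in L^2$. By continuation and density, $\psi''(h)$ commutes with $P$ on the whole ball. Hence $\psi(h)=\psi(Ph)+\psi(h-Ph)$ there.

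It follows that $\frac d{ds}\psi(sP\xi)=\psi'(s\xi)P\xi=i\la\beta(is\xi),P\xi\ra$ for small $s$. The characteristic function of $X_{P\xi}$ is therefore analytic at zero, which gives the formula for the Laplace transform. The same holds for $I-P$. The joint characteristic function of $X_{P\xi}$ and $X_{(I-P)\eta}$ is then real analytic and factorizes near zero, hence everywhere.

2. As $PV$ is symmetric, $\nabla k_P=P\beta$. Form $e_P$ and $K_P$ from $X_{P\theta}$ and $k_P$, with the same $\alpha$. Then $\nabla_zK_P=P\nabla_zK$, and (\ref{yn}) gives
\[
\E\,e_P(sx)e_P(s'x)=\exp\sum_{n\ge1}\frac{(ss')^n}{n}\la PQ_x^{n-1}x,x\ra .
\]
The coefficient of $(ss')^n$ on the left is the square of an $L^2$ norm.
\end{proof}

\section{The splitting of the one-particle space}\label{s3}

\subsection{An identity for the fourth cumulant}

Consider the totally symmetric form
\[
W(x,y,u,v)=2k_4(x,y,u,v)-\la x\circ y,u\circ v\ra-\la x\circ u,y\circ v\ra-\la x\circ v,y\circ u\ra .
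\]
By (\ref{cum}) it equals $\la W_{x,y}u,v\ra$, where
\begin{equation}\label{W}
W_{x,y}=D(x,y)+D(y,x)-L_{x\circ y}.
\end{equation}
This operator is symmetric and, by Lemma \ref{structural}, structural. We also introduce
\[
Z_x=D(x,x)-Q_x,\qquad Z_{x,u}=\tfrac12\big(D(x,u)+D(u,x)-Q_{x,u}\big).
\]
The form $\zeta(x,u;y,v)=\la Z_{x,u}y,v\ra$ has the same symmetries as $A$, and
\begin{equation}\label{ZA}
\{x,u,y\}=Z_{x,u}y+Z_{y,u}x,\qquad \Delta(x,u)y=Z_{y,u}x-Z_{y,x}u .
\end{equation}
The following proposition links $W$ and $Z$.

\begin{proposition}\label{key}
For all $x,u_1,\dots,u_4\in\cN$,
\[
W(Z_xu_1,u_2,u_3,u_4)=W(u_1,Z_xu_2,u_3,u_4).
\]
\end{proposition}

\begin{proof}
Put $u_5=u_6=x$. For distinct indices $i,j,k\in\{1,\dots,6\}$, let $f(j;ik)$ be the value of $W$ on $\{u_i,u_j,u_k\}$ and the three remaining vectors. Given four distinct indices $i,j,k,l$, let $a,b$ be the other two. Then (\ref{str}) for $T=W_{u_a,u_b}$ says that
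\begin{equation}\label{ff}
f(j;ik)+f(l;ik)=f(i;jl)+f(k;jl).
\end{equation}
From now on $\{i,j,k,l\}=\{1,2,3,4\}$, and we write $x$ for either of the indices $5,6$. Let $q_i=\frac12f(i;xx)$ and $d_i=f(x;xi)$. These numbers are obtained from $W(u_1,\dots,u_4)$ by applying $Q_x$, respectively $D(x,x)$, to $u_i$. Four instances of (\ref{ff}) are
\begin{align}
f(x;jk)&=q_j+q_k,\label{fa}\\
f(j;xi)-f(i;xj)&=d_j-d_i,\label{fb}\\
f(i;jk)&=f(j;xi)+f(k;xi)-f(x;jk),\label{fc}\\
f(i;jk)+f(l;jk)&=f(j;il)+f(k;il).\label{fd}
\end{align}
Insert (\ref{fc}) and (\ref{fa}) in each of the four terms of (\ref{fd}). The result is
\[
\sum_{m\in\{j,k\}}\ \sum_{n\in\{i,l\}}\big(f(m;xn)-f(n;xm)\big)=2(q_j+q_k-q_i-q_l).
\]
By (\ref{fb}) the left side is $2(d_j+d_k-d_i-d_l)$. So the numbers $z_i=d_i-q_i$ satisfy $z_j+z_k=z_i+z_l$ for all three pairings of $\{1,2,3,4\}$. Hence they are all equal.
\end{proof}

\begin{remark}
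{\rm The model for this step is the classical fact that the second prolongation of the structure algebra of a simple finite-dimensional complex Jordan pair vanishes except in rank one, see \cite{KN}. The identity above needs neither simplicity nor finite dimension. Up to a factor, $W$ is the covariant derivative of $k'''$ for the metric $k''$. The connection between its vanishing and Jordan algebras appears in \cite{Hi}; compare \cite{C91,CDS}.}
\end{remark}

\subsection{Central projections}

Let $H_0$ be the common kernel of the $Z_x$. Since $\zeta$ and $A$ are expressed through each other, $H_0$ is also the common kernel of the $Q_x$, and all $D(x,y)$ vanish on it.

\begin{lemma}\label{central}
Let $P$ be an orthogonal projection with $PH\perp H_0$ which commutes with all $Z_x$ and $\Delta(x,y)$. Then $P$ is central.
\end{lemma}

\begin{proof}
Put $\eta(y,u;x,v)=\zeta(Py,u;x,v)-\zeta(y,u;x,Pv)$. As $P$ commutes with the $Z_x$, this form is symmetric in each pair and changes sign when the pairs are exchanged. As $P$ commutes with $\Delta(x,u)$, (\ref{ZA}) gives $\eta(y,u;x,v)=\eta(y,x;u,v)$. So $\eta$ is totally symmetric, and therefore zero. Thus $P$ can be moved between any two arguments of $\zeta$, hence of $A$. It commutes with all $D(x,y)$ and $Q_x$.

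Now let $M=(I-P)L_aP$. By (\ref{str2}), $M$ commutes with all $D(x,u)$ and anticommutes with all $Q_u$. The expression
\[
2\la Q_uMy,x\ra=\la D(x,u)My,u\ra=\la\{x,u,y\},M^*u\ra
\]
is symmetric in $x,y$. So $Q_uM=(I-P)Q_uMP$ is self-adjoint, and must vanish. Then $MQ_u=0$ as well. The ranges of the $Q_u$ span a dense subspace of $H_0^\perp\supset PH$. Hence $M=0$, and $P$ commutes with $L_a$.
\end{proof}

\begin{proposition}\label{split}
There is a decomposition $H=H_0\oplus H_1\oplus H_2$ by central projections with the following properties.
\begin{enumerate}
\item On $H_1$ the $Z_x$ commute, and all their joint spectral projections are central.
\item On $H_2$ all $W_{x,y}$ vanish. There is no nonzero closed subspace of $H_2$ which is invariant under the $Z_x$ and on which they commute.
\end{enumerate}
\end{proposition}

\begin{proof}
In the algebra generated by the $Z_x$, let $\mathcal I$ be the ideal generated by commutators. Its common kernel $H_c$ is the largest closed invariant subspace on which the $Z_x$ commute. Put $H_1=H_c\ominus H_0$ and $H_2=H_c^\perp$.

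Each $\Delta=\Delta(x,y)$ is skew-symmetric and structural, so
\begin{equation}\label{der}
[\Delta,Z_u]=2Z_{\Delta u,u}.
\end{equation}
Hence $[\Delta,\mathcal I]\subset\mathcal I$ and $\Delta$ preserves $H_c$. By Lemma \ref{central} the projections onto $H_1$ and $H_2$ are central.

On $H_1$ the self-adjoint operator (\ref{der}) commutes with $Z_u$. By the Kleinecke--Shirokov theorem, a commutator of bounded operators which commutes with one of them has spectral radius zero \cite{Ha}. So $[\Delta,Z_u]=0$ on $H_1$, and Lemma \ref{central} gives the first statement.

For $Z=Z_x$ and $Z'=Z_y$, Proposition \ref{key} and the symmetry of $W$ give
\[
W(ZZ'u,v,a,b)=W(u,Zv,Z'a,b)=W(Z'Zu,v,a,b).
\]
Thus $[Z,Z']$ annihilates the span of the vectors $W_{a,b}v$. This span is invariant, because $ZW_{a,b}=W_{a,b}Z$. It lies in $H_c$, which proves the second statement.
\end{proof}

\section{Elementary measures}\label{s4}

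\subsection{Definition and properties}

Let $\cG$ be a separable real Hilbert space and $(Y,\nu)$ a $\sigma$-finite measure space with separable $L^2(\nu)$. Either may be trivial. In the following list the variables are $\lambda\in\R$, $g\in\cG$ and $f\in L^2(\nu)\cap L^\infty(\nu)$.

\begin{definition}\label{blocks}
A \textbf{block} $\kappa$ is one of the following functions near zero, with its linear term removed.
\begin{enumerate}
\item Poisson--Gauss: $F(g,f)=\frac12|g|^2+\int(e^f-1-f)\,d\nu$.
\item Multinomial: $\log\int e^f d\nu$, where $\nu(Y)=1$ and $f$ is restricted by $\int f\,d\nu=0$.
\item Negative multinomial: $-\log\big(1-\int(e^f-1)\,d\nu\big)$, where $\nu$ is finite.
\item Gamma: $-\log\big(1-\lambda-F(g,f)\big)$.
\item Hyperbolic: $-\log\big(C\cos(\vartheta+\lambda)-\int e^fd\nu\big)$, where $\nu$ is finite, $|\vartheta|<\pi/2$ and $C\cos\vartheta=1+\nu(Y)$.
\item Wishart: $\sum_{n\ge2}\frac1n\tr x^n$. Here $x$ belongs to a simple Euclidean Jordan algebra of rank $r\ge2$ and Peirce constant $a$, or to the space of Hermitian Hilbert--Schmidt operators on $\ell^2(\mathbb F)$, $\mathbb F=\R,\C,\mathbb H$. In the latter case $r=\infty$ and $a=\dim_\R\mathbb F$.
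\end{enumerate}
The Hilbert space of the block is the completion of its space of variables for the scalar product $\kappa''(0)$. The \textbf{admissible masses} are all $p>0$ for types 1, 3, 4, 5, the positive integers for type 2, and for type 6
\[
p\in\{\tfrac a2,\tfrac{2a}2,\tfrac{3a}2,\dots\}\cup\big(\tfrac a2(r-1),\infty\big),
\]
the interval being empty if $r=\infty$.
\end{definition}

For types 1--5 the norm is equivalent to that of $\R\oplus\cG\oplus L^2(\nu)$. In dimension $m$ these are the $(m+1)+1+1+m+1$ types of Casalis \cite{C96}. For type 6 with $r<\infty$ we use Gindikin's theorem \cite[Ch.~VII]{FK}: for $p>0$, the function $\det(1-x)^{-p}$ is near zero the Laplace transform of a probability measure if and only if $p$ is admissible.

\begin{lemma}\label{blockquad}
Let $\kappa$ be a block. For each vector $x$ in its space of variables, $\kappa''(\theta)(x,x)$ is a continuous polynomial of degree at most two in $\nabla\kappa(\theta)$. For admissible $p$, $e^{p\kappa}$ is the Laplace transform of a linear random field.
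\end{lemma}

\begin{proof}
Let $\lambda,g,f$ be the components of $x$. For type 1 we have $\kappa''(\theta)(x,x)=|x|^2+\la\nabla\kappa(\theta),(0,f^2)\ra$. Types 2--5 have the form $\pm\log\Lambda$, and it suffices to check that $\Lambda''(\theta)(x,x)=c\Lambda(\theta)+\Lambda'(\theta)y$ with $c,y$ independent of $\theta$. This holds with $(c;y)$ equal, respectively, to
\[
\big(\textstyle\int f^2d\nu;\ f^2-\int f^2d\nu\big),\quad(0;\ f^2),\quad\big(0;\ (|g|^2+\int f^2d\nu,0,f^2)\big),\quad\big(-\lambda^2;\ (0,f^2+\lambda^2)\big).
\]
For type 6, $z=\nabla\kappa(\theta)=(1-\theta)^{-1}-1$, and $\kappa''(\theta)$ is the quadratic representation of $1+z$.

We describe the fields up to centering. Type 1 is a Gaussian field plus a Poisson field, and type 2 is a sample of $p$ independent points. For types 3 and 4, take the L\'evy process with cumulant function $\int(e^f-1)d\nu$, respectively $\lambda+F$, at an independent Gamma time of shape $p$. For type 5, expand $\Lambda^{-p}$ in powers of $\int e^fd\nu$. This gives a mixture of products of multinomial laws and Meixner laws, the latter with Laplace transforms $(\cos\vartheta/\cos(\vartheta+\lambda))^{p+n}$. Type 6 follows from Gindikin's theorem, with a limit over finite corners when $r=\infty$.
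\end{proof}

\subsection{The components of rank one}

We first recall the description of commutative Hilbert algebras.

\begin{lemma}\label{hilb}
Let $\mathcal B$ be a real commutative associative algebra, separable for a positive semidefinite form which makes multiplications bounded and symmetric. There is an isometry $b\mapsto(g_b,f_b)$ onto a dense subspace of some $\cG\oplus L^2(\nu)$, with $f_b$ bounded, $g_{ab}=0$ and $f_{ab}=f_af_b$.
\end{lemma}

\begin{proof}
Let $\cG$ be the common kernel of the multiplications in the completion. Products are orthogonal to it. Diagonalize the multiplications on $\cG^\perp$, over a measure $m$, so that $b$ acts in the fibre at $y$ as a scalar $f_b(y)$. Commutativity gives $f_a(y)b_y=f_b(y)a_y$ a.e. Using a countable dense set of elements, we get $b_y=f_b(y)w_y$ for a vector $w_y$ spanning the fibre. Take $d\nu=|w_y|^2dm$.
\end{proof}

The next proposition extends the list of \cite{C96} to Hilbert spaces.

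\begin{proposition}\label{rankone}
Let $\eps\in\{0,-1,1\}$. Let $E$ be a separable pre-Hilbert space with a commutative product $\circ$ whose multiplications $L_x$ are bounded and symmetric. Suppose that
\begin{equation}\label{simple}
Q_xy=\eps\la x,y\ra x,\qquad [L_x,L_y]u=\eps\big(\la y,u\ra x-\la x,u\ra y\big).
\end{equation}
Then $E$ is isometric to a dense subspace of the space of variables of a block $\kappa$, in such a way that (\ref{ric}) is solved by $\nabla\kappa(s\xi)$. The type is 1 if $\eps=0$, it is 2 if $\eps=-1$, and it is 3, 4 or 5 if $\eps=1$.
\end{proposition}

\begin{proof}
If $\eps=0$ the product is associative. By Lemma \ref{hilb} the solution of (\ref{ric}) is $(sg_\xi,e^{sf_\xi}-1)=\nabla F(s\xi)$.

Let $\eps=\pm1$. On $\cA=\R1\oplus E$ define a commutative product with unit $1$ by $x*y=x\circ y-\eps\la x,y\ra1$. By (\ref{simple}) its multiplication operators $T_x$ commute, so it is associative. Put $\tau(c1+x)=c$ and $[a,b]=\tau(a*b)$. Then
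\[
[c1+x,c1+x]=c^2-\eps|x|^2,
\]
and the $T_x$ are symmetric for this form and bounded on $\R\oplus\overline E$. Define $\kappa(x)=-\eps\log\tau(e^{T_x}1)$. If $e^{sT_\xi}1=c(s)1+b(s)$, then $\nabla\kappa(s\xi)=b/c$. Since $c'=-\eps\la\xi,b\ra$ and $b'=c\xi+L_\xi b$, this solves (\ref{ric}). It remains to identify $\kappa$.

For $\eps=-1$ apply Lemma \ref{hilb} to $\cA$. The unit forces $\cG=0$ and $f_1=1$. So $\tau(b)=\int f_b\,d\nu$, and we get type 2.

For $\eps=1$ we use Naimark's theorem \cite{Na}: commuting unitary operators on a Pontryagin space with one positive square have a common nonnegative eigenvector. Applied to the operators $e^{isT_x}$, it gives $v=1+h$ with $h\in\overline E_\C$, $\|h\|\le1$ and $T_av=\chi(a)v$. Here $\chi$ is a character of $\cA$, and $\chi(x)=-\la x,h\ra$ on $E$.

\emph{Suppose that $h$ is real.} The ideal $\ker\chi$ consists of the elements $\hat x=x-\chi(x)1$, and
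\[
-[\hat x,\hat x]=|x|^2-\la x,h\ra^2\ge0 .
\]
Multiplications are bounded for this form by (\ref{logc}). Lemma \ref{hilb} gives a map $\hat x\mapsto(g,f)$, and summing the exponential series we find
\[
\tau(e^{T_x}1)=e^{\chi(x)}\big(1-\chi(x)-F(g,f)\big).
\]
If $|h|=1$, the isometry $x\mapsto(\chi(x),g,f)$ extends to $\overline E$ and takes $h$ to $(-1,0,0)$. It is therefore onto $\R\oplus\cG\oplus L^2(\nu)$, and we get type 4. If $|h|<1$, then $\tau$ is continuous on $\ker\chi$ for the form $-[\cdot,\cdot]$, say $-\tau(b)=\la g_b,g^0\ra+\int f_bf^0d\nu$. Evaluation on a product gives
\[
\la g_a,g_b\ra+\int f_af_b\,d\nu=\int f_af_bf^0d\nu .
\]
By density $\cG=0$ and $f^0=1$. Thus $\nu$ is finite, $\chi(x)=\int f\,d\nu$, and we get type 3.

\emph{Suppose that $h$ is not real.} The plane $\Pi$ spanned by the positive vector $1+\operatorname{Re}h$ and the negative vector $\operatorname{Im}h$ is invariant. Its complement for $[\cdot,\cdot]$ is invariant, and is a Hilbert space for $-[\cdot,\cdot]$. Decompose $1=e_1+e_2$ accordingly. Since $1$ is cyclic for $\cA$, the spectral theorem identifies the complement with $L^2(\nu)$, $\nu$ finite, so that $e_2=1$ and $T_a$ is multiplication by a bounded function $\tilde f_a$. Also $e_1=\operatorname{Re}(cv)$ for some $c\ne0$. Hence
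\[
\tau(e^{T_x}1)=\operatorname{Re}\big(Ce^{i\vartheta}e^{\chi(x)}\big)-\int e^{\tilde f_x}d\nu,\qquad C\cos\vartheta=1+\nu(Y).
\]
This is type 5, with $\lambda=\operatorname{Im}\chi(x)$ and $f=\tilde f_x-\operatorname{Re}\chi(x)$. By cyclicity the pairs $(\chi(a),\tilde f_a)$ are dense in $\C\oplus L^2(\nu)$, so the pairs $(\lambda,f)$ are dense in $\R\oplus L^2(\nu)$.
\end{proof}

The case $\eps=0$ describes $H_0$. We turn to $H_1$, using the standard theory of direct integrals \cite{Dix}.

\begin{proposition}\label{H1}
We have $H_1=\int_{S_1}^\oplus H_t\,d\sigma(t)$ over a standard $\sigma$-finite measure space, with central diagonal projections. For a.e.\ $t$ the products of $\cN$ pass to its dense image in $H_t$ and satisfy the assumptions of Proposition \ref{rankone} with $\eps(t)=\pm1$. On $\{\eps=-1\}$ the measure $\sigma$ is a sum of atoms of integer mass.
\end{proposition}

\begin{proof}
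Decompose $H_1$ over the joint spectrum of the $Z_x$, with a measure $m$ and nonzero fibres, so that $Z_x$ is multiplication by a function $Z_x(t)$. By Proposition \ref{split} the diagonal projections $P_B$ are central, so the $L_x$ are decomposable. Moreover $\la P_BZ_xy,y\ra=\la P_BZ_yx,x\ra$ for all $B$, that is,
\[
Z_x(t)|y_t|^2=Z_y(t)|x_t|^2\quad\text{a.e.}
\]
Fix a countable dense $\mathbb Q$-subspace $\cN_0\subset\cN$ closed under both products. We obtain $Z_x(t)=a(t)|x_t|^2$ for $x\in\cN_0$, and $a(t)\neq0$ a.e.\ because $H_1\perp H_0$. Multiply the scalar product of $H_t$ by $|a(t)|$, and put $d\sigma=dm/|a|$ and $\eps=\operatorname{sgn}a$. Then $Z_x(t)=\eps(t)|x_t|^2$, and (\ref{ZA}) and (\ref{LL}) give (\ref{simple}).

Outside one null set these identities hold on $\cN_0$, together with $L_{x,t}y_t=(x\circ y)_t=L_{y,t}x_t$, $|x_t|^2\le\|Z_x\|$ and $\|L_{x,t}\|\le\|L_x\|$. By Lemma \ref{bounded}, the maps $x\mapsto x_t$ and $x\mapsto L_{x,t}$ and all the identities extend to $\cN$.

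Let $x\in\cN_0$, $\delta>0$, and let $B\subset\{\eps=-1,\ |x_t|^2>\delta\}$ be measurable. Then $\sigma(B)<\infty$. By Lemma \ref{indep} the series
\[
\exp\int_B\log(1+s|y_t|^2)\,d\sigma(t)
\]
has nonnegative coefficients for every $y\in\cN$. Take $y=q_n(Z_x)x$, with polynomials $q_n(\lambda)\to|\lambda|^{-1/2}$ uniformly on $[-\|Z_x\|,-\delta]$. Then $|y_t|\to1$ uniformly on $B$. So $(1+s)^{\sigma(B)}$ has nonnegative coefficients, and $\sigma(B)$ is an integer. Countably many of the sets $\{|x_t|^2>\delta\}$ cover $S_1$ up to a null set, and the last assertion follows.
\end{proof}

\subsection{The Wishart components}

On $H_2$ we shall find a Jordan algebra. A priori it could have a continuous part, like the self-adjoint part of a factor of type II$_1$. Positivity of $\mu$ excludes this. We use power associativity, the identity $U_{a^n}=U_a^n$ for the quadratic representation, and the Peirce decomposition, all valid in any real Jordan algebra \cite{Mc}.

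\begin{proposition}\label{H2}
The space $H_2$ is a finite or countable sum, by central projections, of Hilbert spaces of Wishart blocks $\kappa_j$, with scalar products multiplied by admissible masses $p_j$. The component of $\beta(s\xi)$ in the $j$-th summand is $\nabla\kappa_j(s\xi_j)$.
\end{proposition}

\begin{proof}
\emph{1. The Jordan algebra.} Let $E$ be the image of $\cN$ in $H_2$, and put $xy=R_xy=\frac12x\circ y$. By (\ref{W}), $2D(x,x)=L_{x\circ x}$ on $E$. By (\ref{str2}) and (\ref{LL}), $[L_x,D(x,x)]=[L_{x\circ x},L_x]$. Together these give $[R_x,R_{x^2}]=0$. So $E$ is a Jordan algebra, and (\ref{LL}) shows that $Q_x=U_x:=2R_x^2-R_{x^2}$. The solution of (\ref{ric}) is $\sum_{n\ge1}s^n\xi^n$. By Lemma \ref{indep},
\begin{equation}\label{jcum}
\text{the $n$-th cumulant of $X_x$ is }(n-1)!\,\la x^{n-1},x\ra,\qquad n\ge2 .
\end{equation}

\emph{2. The norm.} In any pre-Hilbert Jordan algebra with bounded symmetric multiplications,
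\begin{equation}\label{rad}
\|R_x\|=\varrho(x):=\limsup_n|x^n|^{1/n}.
\end{equation}
Indeed, $\varrho(x)\le\|R_x\|$ is clear. For real $s$ put $a_n=(1+sx)^n-1$, so that $\limsup|a_n|^{1/n}\le1+|s|\varrho(x)$. We have
\[
\la U_{1+sx}^ny,y\ra=|y|^2+2\la a_n,y^2\ra+\la U_ya_n,a_n\ra .
\]
Now (\ref{logc}) gives $\|I+2sR_x+s^2U_x\|\le(1+|s|\varrho(x))^2$. Letting $s\to0$ from both sides proves (\ref{rad}).

For a polynomial $f(\lambda)=\lambda g(\lambda)$ we have $f(x)=g(R_x)x$. Applying this to the powers of $f$, we deduce from (\ref{rad}) that
\begin{equation}\label{fcal}
\|R_{f(x)}\|\le\max\{|f(\lambda)|:|\lambda|\le\|R_x\|\}.
\end{equation}
In particular, by polarization, $\|R_{xy}\|\le2\|R_x\|\|R_y\|$.

\emph{3. Completion.} By Zorn's lemma, extend $E$ to a maximal Jordan algebra $J\subset H_2$ which has bounded symmetric multiplications and satisfies (\ref{jcum}). Let $x_n\in J$ converge in $H$, with $\sup\|R_{x_n}\|<\infty$. Then $R_{x_n}$ converges strongly, because $R_{x_n}y=R_yx_n$. Products of two such sequences are again such sequences. By (\ref{jcum}) the moments of $X_{x_n}$ of each order are bounded, so they converge to those of the limit. These limits thus form an algebra with the same properties, and by maximality they belong to $J$.

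By (\ref{fcal}) and bounded pointwise approximation, $f(x)=g(R_x)x$ lies in $J$ for every bounded piecewise continuous $g$, and this calculus is multiplicative. For $g=1_{\{0\}}$ the element has square zero. By (\ref{rad}) it is annihilated by all $R_y$, hence by all $Z_y$, so it is zero. Consequently each $x\in J$ is a limit of linear combinations of its spectral idempotents $1_I(x)$, where $I$ is an interval away from zero. Also $1_{\{|\lambda|>\delta\}}(x)\ne0$ for $0<\delta<\varrho(x)$.

\emph{4. Idempotents cannot be small.} On a simple finite-dimensional subalgebra of rank at least two, the scalar product is $p\tr(xy)$, where $p$ is the squared norm of any of its primitive idempotents. By (\ref{jcum}) and Gindikin's theorem, $p$ is admissible. We claim that
\begin{equation}\label{half}
|c|^2\ge\tfrac12\quad\text{for every nonzero idempotent } c\in J .
\end{equation}
Write $J(c,\lambda)$ for the eigenspaces of $R_c$ in $J$.

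Suppose first that $0\ne u\in J(c,\frac12)$. Odd powers of $u$ lie in $J(c,\frac12)$. Applying $\operatorname{sgn}(\lambda)1_{\{|\lambda|>\delta\}}$ to $u$, we get $0\neq v\in J(c,\frac12)$ with $v^3=v$. The idempotent $v^2$ is a sum of orthogonal idempotents $c'\in J(c,1)$ and $c''\in J(c,0)$. The Jordan identity gives $c'v=(cv^2)v=(cv)v^2=v/2$, and so $c''v=v/2$. Thus $c',c'',v$ span a copy of the real symmetric $2\times2$ matrices, and $|c|^2\ge|c'|^2\ge\frac12$.

Now suppose $|c|^2<\frac12$. Every idempotent $c'\in J(c,1)$ has $|c'|\le|c|$, hence $J(c',\frac12)=0$. So $R_{c'}$ is the projection onto an ideal and commutes with all $R_y$. By Step 3, $R_x$ commutes with all $R_y$ for every $x\in J(c,1)$. Therefore $R_cH_2$ is invariant under the $R_y$, and the operators $R_yR_c=R_{cy}$ commute. The same is then true of the $Z_y$. Proposition \ref{split} gives $c=0$, proving (\ref{half}).

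\emph{5. Decomposition.} For $0<\delta<\|R_x\|$ we now have $|x|\ge\delta\,|1_{\{|\lambda|>\delta\}}(x)|\ge\delta/\sqrt2$. Thus $\|R_x\|\le\sqrt2|x|$ and $J=H_2$. By (\ref{half}) each idempotent is a finite orthogonal sum of primitive ones. By Step 3, $J(c,1)=\R c$ if $c$ is primitive.

Choose a maximal orthogonal family $(c_i)$ of primitive idempotents. It is at most countable, and $J$ is the Hilbert sum of the Peirce spaces $J_{ij}$, $J_{i0}$ and $J_{00}$. The closed subalgebra $J_{00}$ has no nonzero idempotent, so it is zero. If $u\in J_{i0}$, then $u^2\in\R c_i$ and $u^3=(c_iu^2)u=(c_iu)u^2=u^3/2$. So $u^3=0$ and $u=0$. If $i\neq j$ and $M\subset J_{ij}$ has finite dimension $a\ge1$, then $\R c_i+\R c_j+M$ is a simple subalgebra of rank two with Peirce constant $a$. By Step 4, $a\le2|c_i|^2$. Hence all $J_{ij}$ are finite-dimensional.

For a finite set $N$ of indices, $J_N=\sum_{i,j\in N}J_{ij}$ is therefore a Euclidean Jordan algebra. We apply the finite-dimensional structure theory \cite[Ch.~III--V]{FK}. The relation $J_{ij}\ne0$ is an equivalence relation, and its classes split $J$ into orthogonal closed ideals. Classes with one element are excluded by Proposition \ref{split}. A finite class gives a simple algebra of rank at least two. Within an infinite class, $J_N$ is the algebra of Hermitian $|N|\times|N|$ matrices over a fixed $\mathbb F=\R,\C$ or $\mathbb H$ as soon as $|N|\ge4$. Automorphisms of a corner extend to the next larger matrix algebra, so these identifications can be chosen compatibly along an increasing sequence of sets $N$. The closure is the algebra of Hermitian Hilbert--Schmidt operators. Its constant $p$ is admissible in every finite rank, so it is a multiple of $a/2$.

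In each summand $\sum_{n\ge1}s^n\xi_j^n=\nabla\kappa_j(s\xi_j)$, which completes the proof.
\end{proof}

\section{Analysis on spaces with an orthogonal Appell system}\label{s5}

\subsection{The classification}

We can now state the main result. The equalities in it are equalities of Taylor series in $s$.

\begin{theorem}\label{main}
Let $\mu$ be a centered analytic measure on $\cN'$ and let $\alpha$ be a transformation with $\alpha'(0)=I$. The following are equivalent.
\begin{enumerate}
\item The generalized Appell system of $(\mu,\alpha)$ is orthogonal.
\item We have $\alpha^{-1}=\nabla\log l_\mu$, and there is a decomposition $H=\int_S^\oplus H_t\,d\sigma(t)$ over a standard $\sigma$-finite measure space, in which $H_t$ is the Hilbert space of a block $\kappa_t$, with the following property. For every $\xi\in\cN$ and a.e.\ $t$, the vector $\xi_t$ lies in the space of variables of $\kappa_t$, and
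\begin{equation}\label{fib}
\big(\alpha^{-1}(s\xi)\big)_t=\nabla\kappa_t(s\xi_t).
\end{equation}
\end{enumerate}
In this case
\begin{equation}\label{lap}
\log l_\mu(s\xi)=\int_S\kappa_t(s\xi_t)\,d\sigma(t).
\end{equation}
The decomposition can be chosen so that type 1 occurs at most once, types 2 and 6 occur only at atoms of admissible mass, and the parts of the field over disjoint measurable subsets of $S$ are independent.
\end{theorem}

\begin{proof}
Assume orthogonality. Then $\beta=\nabla k$ by Proposition \ref{quad}. Split $H$ by Proposition \ref{split}. Apply Proposition \ref{rankone} to $H_0$, which, if nonzero, gives one atom of mass one. Apply Propositions \ref{H1} and \ref{rankone} to $H_1$, and Proposition \ref{H2} to $H_2$. The maps $\xi\mapsto\xi_t$ respect both products, so uniqueness in (\ref{ric}) gives (\ref{fib}). Taking the scalar product with $\xi$ and integrating in $s$ gives (\ref{lap}). All diagonal projections are central, and Lemma \ref{indep} gives independence.

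Conversely, by polarization (\ref{fib}) holds a.e.\ as an identity of formal series on any given finite-dimensional subspace of $\cN$. Differentiate it in a direction $x\in\cN$. By Lemma \ref{blockquad},
\[
\big\la(\beta'(\theta)x)_t,x_t\big\ra=\kappa_t''(\theta_t)(x_t,x_t)=q_t\big(\beta(\theta)_t\big),
\]
where $q_t$ is a polynomial of degree at most two. Substitute $\theta=\alpha(sz)$; to each finite order in $s$ this involves only a finite-dimensional subspace. The right side becomes $q_t(sz_t)$. After integration in $t$, the coefficients of $s^n$, $n\ge3$, in $\la V(sz)x,x\ra$ vanish. Proposition \ref{quad} gives orthogonality.
\end{proof}

The finite-dimensional case answers the question of \cite{Le}.

\begin{corollary}\label{letac}
A natural exponential family on $\R^m$ has a variance function which is a polynomial of degree at most two if and only if it is the image, under an invertible affine map, of a product of simple quadratic families and Wishart families on irreducible symmetric cones.
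\end{corollary}

\begin{proof}
Let the variance function have degree at most two. Let $\mu$ be a member of the family with parameter in the interior of the parameter set, translated to have mean zero. Then $\nabla k$ has a local holomorphic inverse $\alpha$, and $V$ is the variance function. By Proposition \ref{quad}, Theorem \ref{main} applies. As $H$ is finite-dimensional, (\ref{lap}) is a finite sum in independent groups of variables. The terms of types 1--5 are simple quadratic by (\ref{simple}), and the others are Wishart. The converse follows from Lemma \ref{blockquad}.
\end{proof}

\begin{remark}
{\rm By Lemma \ref{blockquad}, every block with every admissible mass defines a random field, so the restrictions on the masses cannot be strengthened. Whether $\nabla k$ is a transformation of a prescribed space $\cN$ depends on the choice of test functions. We have worked with holomorphic transformations, as in \cite{KSS,KSSU}, and used this in Lemma \ref{bounded}. Divergent formal transformations in infinite dimension are not considered here.}
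\end{remark}

\subsection{Chaos decomposition}

Let $(\mu,\alpha)$ be orthogonal, and put $\gamma_n(z,w)=\la y_n,z\ra$ with $y_n$ as in (\ref{yn}). In the decomposition constructed above, $\gamma_n=\int_S\gamma_{n,t}\,d\sigma(t)$. For types 1--5, (\ref{simple}) gives
\[
\gamma_{n,t}(z,w)=\eps(t)^{n-1}\la z_t,w_t\ra^n\qquad(0^0=1).
\]
For type 6 one uses (\ref{yn}) with $Q=U$; for matrices and operators this gives $\gamma_{n,t}=\operatorname{Re}\tr\big((z_tw_t)^n\big)$, with the operator product. Define a form on the algebraic symmetric tensor power of $\cN$ by polarizing
\begin{equation}\label{sp}
(z^{\otimes n},w^{\otimes n})_n=\sum_{\pi\in\mathfrak S_n}\ \prod_{c\ \mathrm{cycle\ of}\ \pi}\gamma_{|c|}(z,w).
\end{equation}

\begin{theorem}\label{chaos}
For every orthogonal pair,
\[
\E P_n^\alpha(z)P_m^\alpha(w)=\delta_{nm}\,n!\,(z^{\otimes n},w^{\otimes n})_n .
\]
Let $\mathcal F_n$ be the Hilbert space obtained from (\ref{sp}) by factoring out null vectors and completing. Then $z^{\otimes n}\mapsto P_n^\alpha(z)$ extends to a unitary map from $\bigoplus_{n\ge0}\mathcal F_n$, with squared norm $\sum_nn!\,|f^{(n)}|_n^2$, onto $L^2(\mu)$.
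\end{theorem}

\begin{proof}
By Euler's formula, $K_n=\gamma_n/n$. There are $n!/\prod_j(j^{i_j}i_j!)$ permutations with $i_j$ cycles of length $j$. Hence $e^K=\sum_n(z^{\otimes n},w^{\otimes n})_n/n!$, and we compare coefficients in (\ref{K}), as in \cite{KSSU}.

Further, $P_n^\alpha(z)-X_z^n$ is a polynomial of degree less than $n$ in finitely many $X_\xi$. So the $P_n^\alpha(z)$ span all polynomials in the $X_\xi$. These are dense in $L^2(\mu)$, because all finite-dimensional marginals of $\mu$ have exponential moments.
\end{proof}

\begin{example}
{\rm Let $S=\R^d$, $\xi_t=\xi(t)$ and $\kappa_t(\lambda)=-\log(1-\lambda)-\lambda$. Then $\alpha(z)=z/(1+z)$, and Theorem \ref{chaos} is the result (\ref{gamma}) of \cite{KSSU}. One-dimensional fibres of types 3 and 5 give the Pascal and Meixner spaces of \cite{Ly}.}
\end{example}

\begin{example}
{\rm Consider an analytic $\R^m$-valued L\'evy noise, $k(\varphi)=\int\psi(\varphi(x))\,dx$ on $C_0^\infty(\R^d,\R^m)$. Here $\nabla k$ acts pointwise, so the noise has an orthogonal Appell system exactly when $\psi$ has a quadratic variance function. Multinomial and Wishart laws are not infinitely divisible. So this happens exactly when, in suitable linear coordinates, $\psi$ is a sum of positive multiples of blocks of types 1, 3, 4, 5 in separate groups of variables.}
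\end{example}

\begin{example}
{\rm Take a homogeneous Poisson process on $\R^d$ whose intensity is a Gamma variable of shape $p$. It is stationary, but does not have independent values. On $\cD$ it is a single block of type 4 and mass $p$, with $\cG=0$, $\lambda=\int\varphi\,dx$ and $f=\varphi$. Its transformation is not local:
\[
\alpha(z)=\log\Big(1+\frac{z}{1+\int z\,dx}\Big).
\]
The scalar product (\ref{sp}) becomes
\[
(z^{\otimes n},w^{\otimes n})_n=p(p+1)\cdots(p+n-1)\Big(\int zw\,dx+\int z\,dx\int w\,dx\Big)^n .
\]}
\end{example}

\end{document}
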